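\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\L{\Lambda}\def\G{\Gamma}\def\g{\gamma}\def\d{\delta}\def\s{\sigma}
\newcommand{\R}{\mathrm R}\newcommand{\h}{\mathrm H}\newcommand{\T}{\mathrm T}
\newcommand{\bA}{\mathbb A}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sF}{\mathscr F}\newcommand{\sG}{\mathscr G}\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}\newcommand{\sM}{\mathscr M}\newcommand{\sQ}{\mathscr Q}
\newcommand{\sV}{\mathscr V}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}\newcommand{\ot}{\otimes}
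\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Discriminant cycle and quadratic conductor formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
To a self-dual $\ell$-adic complex on a smooth variety of odd characteristic, we attach a cycle on the cotangent bundle whose coefficients are square classes of the coefficient field. It computes the discriminant of the duality pairing in the way the characteristic cycle computes the rank: we prove a Milnor formula, an index formula and a conductor formula, in every dimension and for arbitrary ramification. As an application, the $\ell$-adic Tate module of a Jacobian with its Weil pairing gives the order of the component group of the N\'eron model modulo $\ell$-adic squares, $p$-part included.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
The Grothendieck-Ogg-Shafarevich formula and its generalizations, among them the conductor formula of Hu \cite{Hu}, compute the rank and the conductor of $\ell$-adic cohomology as intersection numbers on a cotangent bundle. When the sheaf is self-dual, its cohomology is a quadratic space, and the rank is only the first of its invariants. We prove here that the discriminant is also an intersection number, both globally and in a degenerating family.

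\subsection{}\label{setting}
Let $k$ be an algebraically closed field of characteristic $p>2$ and $\ell\neq p$ a prime. Let $\L$ be a finite extension of $\bQ_\ell$, or a finite field of odd characteristic $\ell$. We write the group $G=\L^\times/(\L^\times)^2$ additively and denote by $\{a\}$ the class of $a\in\L^\times$.

A \emph{symmetric complex} on a $k$-scheme $X$ is an object $\sF$ of $D^b_c(X,\L)$ with a perfect symmetric pairing $\sF\ot\sF\to\sK_X$, where $\sK_X$ is the dualizing complex. An example is the intersection complex of an orthogonal local system if $\dim X$ is even, or of a symplectic one if $\dim X$ is odd. If $X$ is proper, we put
\begin{equation}\label{defdisc}
\d(X,\sF)=\{\det \h^0(X,\sF)\}+\sum_{i>0}\dim\h^i(X,\sF)\cdot\{-1\}\in G .
\end{equation}
This is the determinant of the class of $\R\G(X,\sF)$ in the Grothendieck-Witt group of $\L$. If $\L$ is finite, that class is determined by $\d(X,\sF)$ and the Euler-Poincar\'e characteristic.

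Assume that $X$ is smooth of pure dimension $n$, and let $SS(\sF)\subset\T^*X$ be the singular support (cf.\ \ref{cones}). For a function $f:X\to\bA^1$, let $Z(f)$ be the set of points $x$ with $df(x)\in SS(\sF)$. If $\sL$ is the Artin-Schreier sheaf, the nearby cycles $\Phi(\sF,f)$ of $\sF\ot\sL(tf)$ at $t=\infty$ are supported on $Z(f)$. They carry a hermitian pairing and a semilinear Galois action. For an open and closed subset $Z$ of $Z(f)$ which is proper over $k$, these two structures on $\R\G(Z,\Phi(\sF,f))$ define a square class (cf.\ \ref{defdelta})
\[
\d(\sF,f,Z)\in G .
\]
If $X$ is a curve and $f$ is a local coordinate at a point $y$, we write $\d_y(\sF)$ for $\d(\sF,f,\{y\})$. It depends only on the restriction of $\sF$ to the henselization at $y$. In this case $\Phi(\sF,f)_y$ is Laumon's local Fourier transform, and its rank is, up to sign, the Artin conductor $a_y(\sF)$. Thus $\d_y$ is to the conductor what the discriminant is to the rank.

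\begin{theorem}\label{main}
Let $\sF$ be a symmetric complex on a smooth $k$-scheme $X$ of pure dimension $n$. There exists a unique linear combination $DC(\sF)$ of the irreducible components of $SS(\sF)$, with coefficients in $G$, such that
\begin{equation}\label{mainformula}
\d(\sF|_U,f,Z)=(DC(\sF),df)_{\T^*U,Z}
\end{equation}
for every quasi-projective $U$ \'etale over $X$, every $f:U\to\bA^1$ and every open and closed subset $Z$ of $Z(f)$ which is proper over $k$.
\end{theorem}

We call $DC(\sF)$ the \emph{discriminant cycle} of $\sF$. When $Z$ is a point, \eqref{mainformula} is a Milnor formula. On a curve, it shows that $\d_y(\sF)$ is the coefficient of the fiber $\T^*_yX$, and so does not depend on the coordinate. Since $Z$ may have any dimension, the theorem also contains the two following formulas.

\begin{corollary}\label{maincor}
Let $X$ and $\sF$ be as in {\rm\ref{main}}.
\begin{itemize}
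\item[(i)] If $X$ is projective, then $\d(X,\sF)=(DC(\sF),\T^*_XX)_{\T^*X}$.
\item[(ii)] Let $f:X\to Y$ be a projective morphism to a smooth curve, which is $SS(\sF)$-transversal outside the fiber of a closed point $y$. Then
\[
\d_y(\R f_*\sF)=(DC(\sF),df)_{\T^*X,X_y},
\]
where $df$ is the pull-back of the differential of a local coordinate at $y$.
\end{itemize}
\end{corollary}

Part (ii) applies, for projective $f$, to the intermediate extension of a self-dual local system in the situation of \cite{Hu}, with no condition on its ramification along the special fiber.

Already for the constant sheaf on a surface, (ii) has an arithmetic consequence. Grothendieck computed the prime-to-$p$ part of the component group of a N\'eron model from the Tate modules (\cite{SGA7} IX \S 11). The next result, a multiplicative counterpart of Ogg's formula, also sees the $p$-part.

\begin{theorem}\label{jac}
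Let $Y$ be a smooth connected $k$-curve, $y$ a closed point of $Y$ and $J$ the Jacobian of a smooth projective geometrically connected curve over $k(Y)$. Let $c_y(J)$ be the order of the component group of its N\'eron model at $y$, and $a_y(J)$ its conductor exponent at $y$. Let $\sV$ be the local system $V_\ell J$ on a dense open subscheme $j:Y^\circ\to Y$, equipped with the Weil pairing, whose sign is fixed in {\rm\ref{proofjac}}.
\begin{itemize}
\item[(i)] We have $\d_y(j_*\sV[1])=\{(-1)^{a_y(J)}c_y(J)\}$ in $\bQ_\ell^\times/(\bQ_\ell^\times)^2$.
\item[(ii)] If $J^{(p)}$ is the Frobenius twist of $J$, then $p^{a_y(J)}\,c_y(J)\,c_y(J^{(p)})$ is a perfect square.
\end{itemize}
\end{theorem}

Taking for $\ell$ a prime such that $p$ is not a square in $\bQ_\ell$, we recover the parity of the $p$-adic valuation of $c_y(J)$ from prime-to-$p$ data.

\subsection{}
The proof of \ref{main} has three steps. First, we show that $\d(\sF,f,Z)$ is conserved when $f$ is deformed. This produces $DC(\sF)$ and gives \eqref{mainformula} for finite $Z$. The idea of deriving a cycle from such a continuity property is due to Deligne and Saito \cite{Sa1}. Perturbation by a generic function is also used in \cite{BXY}.

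Second, we prove the index formula. On $\bP^1$, we compare $t=0$ with $t=\infty$ in the Fourier transform, as Laumon did for the product formula of $\varepsilon$-factors \cite{La}. In higher dimension, we use a generic pencil of quadrics. By Springer's theorem, every closed point of the generic quadric has even degree. Since $2G=0$, all the terms supported on this quadric vanish, and we never have to compute them.

Third, we argue by induction on $\dim Z$. We replace $f$ by a function on a vector bundle of rank $2$ over $X$, which admits a deformation with a smaller characteristic locus. The error is again supported on a generic quadric. This step applies the index formula to $\Phi(\sF,f)$ itself, which is not a symmetric complex. We therefore work throughout with a larger class of complexes, stable under $\Phi$, and prove the theorem for all of them (\ref{general}).

\subsection{}
The numerical problem studied in \cite{Hu} has since been solved in general. Beilinson \cite{Be} and Saito \cite{Sa1} constructed the singular support and the characteristic cycle, and Saito proved the index formula \cite{Sa1} and the conductor formula \cite{Sa2}. Extensions to the proper case and to non-isolated characteristic points are found in \cite{Ab}, \cite{YZ}, \cite{SXY} and \cite{BXY}. These works do not take a pairing into account. The refinement closest in form to ours is Takeuchi's epsilon cycle \cite{Ta}, which computes the determinant of the Galois action on cohomology up to roots of unity. The quadratic conductor formulas of \cite{LPS} are of another nature, since they concern quadratic forms over the base field and not over the coefficient field.

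In topology, the signature with twisted coefficients was studied by Meyer \cite{Me}, and its multiplicativity modulo $4$ was proved in \cite{HKR}; Corollary \ref{twist} is an analogue of these results. Abdurrahman and Venkatesh \cite{AV} computed, under some restrictions, the spinor norm of Frobenius on the cohomology of an unramified symplectic sheaf on a curve. For the intersection form of a smooth projective variety with constant coefficients we refer to \cite{Sig}, and we claim no novelty for that case of \ref{maincor}(i).

We do not treat $p=2$ or mixed characteristic. For an $\ell$-adic field $\L$, we compute the discriminant but not the Hasse invariant. The latter is determined by the rank and the discriminant if $\ell$ is odd and $\sF$ has a self-dual integral model.

\subsection{}
After fixing notation in \S 2, we develop the linear algebra in \S 3 and define the local invariants in \S 4. The discriminant cycle is constructed in \S 5. We treat the projective line in \S 6 and the index formula in \S 7. The results stated above are proved in \S 8.

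\section{Notation}

\subsection{}
We keep $k$, $\L$ and $G$ as in \ref{setting}. The field $k$ will often be replaced by an algebraically closed extension, and all statements are meant for all such extensions. Unless they are introduced as henselizations or limits, $k$-schemes are separated and of finite type.

\subsection{}\label{AS}
Put $A=\L[\xi]/(1+\xi+\dots+\xi^{p-1})$. It is a Galois $\L$-algebra with group $\bF_p^\times$. We denote its norm by $\mathrm N$ and the involution $\xi\mapsto\xi^{-1}$ by a bar. Fix a compatible system $(\zeta_m)_{p\nmid m}$ of primitive roots of unity in $k$, and put $\zeta=\zeta_{p-1}\in\bF_p^\times$. Let $\s$ be the automorphism of $A$ with $\s(\xi^\zeta)=\xi$. It generates the Galois group, and $\s^{(p-1)/2}$ is the bar involution.

Let $\sL$ be the $A$-sheaf of rank $1$ on $\bA^1_y$ whose sections are the functions $e$ on the covering $v^p-v=y$ such that $e(y,v+1)=\xi e(y,v)$. The formula $e\mapsto\s(e(\zeta y,\zeta v))$ defines a $\s$-semilinear isomorphism $\zeta^*\sL\to\sL$. It is compatible with the pairing $(e,e')\mapsto e\ol{e'}$, with the trivialization of $\sL$ at $y=0$, and with the isomorphism $\sL(y+y')\cong\sL(y)\ot\sL(y')$. Here $\sL(f)$ stands for $f^*\sL$.

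\subsection{}\label{tau}
Let $\wt\Gm$ be the spectrum of $k[t^{\pm1/m};\,p\nmid m]$ and $\tau$ its automorphism $t^{1/m}\mapsto\zeta_{m(p-1)}t^{1/m}$. It covers $t\mapsto\zeta t$. For $c\in\{0,\infty\}$, let $\eta_c$ be the generic point of the henselization of $\bP^1_t$ at $c$, and $\ol\eta_c$ a separable closure of $\eta_c\times_{\Gm}\wt\Gm$. The Galois group of $\ol\eta_c$ over $\eta_c/\bF_p^\times$ is an extension of the procyclic group generated by $\tau$ by the wild inertia group. We choose a lift $\tau_c$ of $\tau$ of pro-order prime to $p$. By the Schur-Zassenhaus theorem, it exists and is unique up to conjugation by wild inertia.

\subsection{}\label{cones}
Let $X$ be smooth of pure dimension $n$ and $\sF\in D^b_c(X,A)$. A \emph{support cone} of $\sF$ is a closed conical subset $C\subset\T^*X$ of pure dimension $n$ containing $SS(\sF)$. By (\cite{Be} 1.3, 1.4), $SS(\sF)$ is one, and support cones are preserved by extension of $k$. We use the following properties (\cite{Be} 1.3, 2.2; \cite{Sa1} 8.13).
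\begin{itemize}
\item[(a)] A $C$-transversal morphism $X\to Y$ is universally locally acyclic relatively to $\sF$.
\item[(b)] If $\varphi:X'\to X$ is a $C$-transversal morphism of smooth schemes, then $SS(\varphi^*\sF)\subset\varphi^\circ C$ and $\varphi^*\sF\ot\varphi^!A\to\varphi^!\sF$ is an isomorphism.
\end{itemize}
When $\L$ is $\ell$-adic, $SS(\sF)$ means the singular support of the reduction of a chosen integral model. Arguments on local acyclicity are then applied to this model modulo the powers of $\ell$, and one passes to the limit.

For $f:X\to\bA^1$, we put $Z(f)=df^{-1}(C)$. Let $Z$ be open and closed in $Z(f)$ and proper over $k$. For a linear combination $D$ of the components of $C$, we denote by $(D,df)_Z$ the degree of the part supported on $Z$ of the refined pull-back $df^!D$ (\cite{Fu} 6.2). If $X$ is proper, $(D,0)$ is the intersection number with the zero section.

\section{Preliminaries on hermitian modules}

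\subsection{}
A \emph{$\s$-module} is a finitely generated graded $A$-module $W$ with a $\s$-semilinear graded bijection $\g$. No condition is imposed on $\g^{p-1}$. Since $\s$ permutes the factors of $A$ transitively, each $W^i$ is free. The $\s$-modules form an abelian category. We denote by $W^*$ the antilinear dual, with $(W^*)^i=(W^{-i})^*$, and we put
\[
\nu(W)=\sum_i\{(-1)^{\rk W^i}\,\mathrm N(\det(\g|W^i))\}\in G .
\]
The determinant is taken in a basis, and its norm does not depend on that basis. The invariant $\nu$ is additive in exact sequences, and $\nu(W[1])=\nu(W^*)=\nu(W)$.

\subsection{}\label{herm}
A \emph{$\s$-hermitian module} is a $\s$-module $V$ with perfect sesquilinear pairings $h:V^i\times V^{-i}\to A$ such that
\[
h(y,x)=(-1)^i\,\ol{h(x,y)},\qquad h(\g x,\g y)=\s(h(x,y)).
\]
Let $M$ be the even part $V^{\rm ev}$, which is hermitian, or the odd part $V^{\rm odd}$, which is skew-hermitian of even rank. In a basis of $M$, let $c$ be the determinant of $\g$ and $\beta$ that of $h$. Then $\ol\beta=\beta$ and $c\ol c=\s(\beta)/\beta$. Hence
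\[
\mathrm N(c)=\prod_{0\leqslant j<(p-1)/2}\s^j(c\ol c)=\ol\beta/\beta=1 .
\]
A change of basis of determinant $v$ replaces $(c,\beta)$ by $(c\,\s(v)/v,\ v\ol v\beta)$. By Hilbert's theorem 90, there is a basis with $c=1$. In such a basis $\beta$ lies in $\L^\times$, and its class $\beta(M)\in G$ is well defined. We put
\[
\d(V)=\beta(V^{\rm ev})+\beta(V^{\rm odd})+\tfrac12\rk(V^{\rm odd})\{-1\}.
\]
This is additive for orthogonal sums.

\begin{lemma}\label{linalg}
Let $V$ be a $\s$-hermitian module.
\begin{itemize}
\item[(i)] If $W$ is a $\s$-submodule with $W\subset W^\perp$, then $\d(V)=\d(W^\perp/W)+\nu(W)$.
\item[(ii)] There is a continuous homomorphism $\theta:\{u\in A\,;\,u\ol u=1\}\to G$ such that replacing $\g$ by $g\g$, for a graded $A$-linear isometry $g$, adds $\theta(\det g)$ to $\d(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Treat the even and the odd parts separately. Let $r$ be the rank of the corresponding part of $W$, and $\lambda$ the determinant of $\g$ in a basis of it. Complete this basis by lifts of a basis of $W^\perp/W$ with invariants $(1,\beta')$, and then by vectors dual to the basis of $W$. We get $c=\lambda/\ol\lambda$. We get $\beta=(-1)^r\beta'$ in the even case and $\beta=\beta'$ in the odd case. To make $c=1$, we take $v=\prod_{0\leqslant j<(p-1)/2}\s^j(\lambda)$, which multiplies $\beta$ by $v\ol v=\mathrm N(\lambda)$. In the odd case, the sign $(-1)^r$ comes from the last term in the definition of $\d$.

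(ii) If $u\ol u=1$, then $\mathrm N(u)=1$, so $u=v/\s(v)$ for some $v$, and $v\ol v\in\L^\times$. Put $\theta(u)=\{v\ol v\}$. This is a homomorphism, and it is continuous because it kills the squares. The assertion follows from the rule for a change of basis.
\end{proof}

In particular, if $V=V_0\ot_\L A$ and $\g=1\ot\s$, for a graded $\L$-vector space $V_0$ with a perfect symmetric pairing, then $\d(V)$ is given by the formula \eqref{defdisc}.

\subsection{}\label{defB}
Let $S$ be the henselization of $\bA^1_s$ at $0$, and $\ol B$ that of $\bA^1_s\times\bP^1_t$ at $(0,\infty)$. We identify $S$ with the divisor $t=\infty$ of $\ol B$ and put $B=\ol B-S$. Let $T$ be $\Gm$ or $B$, and put $\wt T=T\times_{\Gm}\wt\Gm$. The automorphism $\tau$ acts on $\wt T$, fixing $s$.

Let $\sG$ be a graded lisse $A$-sheaf on $\wt T$, with a perfect pairing which is hermitian as in \ref{herm}, and with a compatible $\s$-semilinear isomorphism $\tau^*\sG\to\sG$. A geometric point $b$ and a path between $b$ and $\tau b$ make $\sG_b$ a $\s$-hermitian module.

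\begin{lemma}\label{path}
The class $\d(\sG_b)$ depends neither on $b$ nor on the path.
\end{lemma}

\begin{proof}
By \ref{linalg}(ii), the dependence on the path is given by a continuous homomorphism $\pi_1(\wt T,b)\to G$. Since $p\neq2$, the connected scheme $\wt T$ has no non-trivial \'etale double covering; for $T=B$, this is Abhyankar's lemma. So the homomorphism is zero. Transport along a path from $b$ to another point gives the independence of $b$.
\end{proof}

\section{Hermitian complexes and nearby cycles}

\begin{definition}
A \emph{$\s$-hermitian complex} on a $k$-scheme $X$ is an object $\sF$ of $D^b_c(X,A)$ with a perfect hermitian pairing $h:\sF\ot\ol\sF\to\sK_X$ and a $\s$-semilinear automorphism $\g$ such that $h\circ(\g\ot\g)=\s\circ h$.
\end{definition}

All identities are meant in the derived category, with the usual sign rule. A symmetric complex $\sF$ over $\L$ defines the $\s$-hermitian complex $\sF\ot_\L A$, with $\g=1\ot\s$.

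\subsection{}\label{hyp}
The $\s$-hermitian complexes are stable under orthogonal sums, \'etale pull-back, external products and proper push-forward. If $X$ is proper, $\h^*(X,\sF)$ is a $\s$-hermitian module, and we denote its invariant by $\d(X,\sF)$. This extends \eqref{defdisc}.

A complex $\sM$ with a $\s$-semilinear automorphism defines the hyperbolic $\s$-hermitian complex $\mathrm{Hyp}(\sM)=\sM\oplus\mathbf D_X\ol\sM$, where $\mathbf D_X$ is Verdier duality. If $X$ is proper, \ref{linalg}(i) gives
\begin{equation}\label{hypeq}
\d(X,\mathrm{Hyp}(\sM))=\nu(\h^*(X,\sM)).
\end{equation}

\subsection{}\label{Phi}
Let $c\in\{0,\infty\}$. Let $\sM$ be a complex on $X\times\eta_c$ with a perfect hermitian pairing and a compatible $\s$-semilinear isomorphism $\zeta^*\sM\to\sM$. Nearby cycles commute with duality (\cite{Il} 4.2). Hence the nearby cycles $\Psi_c(\sM)$, with the automorphism induced by $\tau_c$, form a $\s$-hermitian complex on $X$. By \ref{tau}, its isomorphism class does not depend on the lift $\tau_c$.

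For a $\s$-hermitian complex $\sF$ on $X$ and $f:X\to\bA^1$, we put
\[
\Phi(\sF,f)=\Psi_\infty(\sF\ot_A\sL(tf)),
\]
where the semilinear map is the tensor product of $\g$ and of the map of \ref{AS}. This construction commutes with \'etale pull-back, with proper push-forward over $\bA^1$, and with extension of $k$ (\cite{SGA45} Th.\ finitude 3.7). The K\"unneth formula (\cite{Il} 4.7) gives an isomorphism of $\s$-hermitian complexes
\begin{equation}\label{kunneth}
\Phi(\sF_1\boxtimes\sF_2,\,f_1+f_2)\cong\Phi(\sF_1,f_1)\boxtimes\Phi(\sF_2,f_2).
\end{equation}

\begin{lemma}\label{ula}
Let $U$ be a scheme of finite type over a noetherian base $S'$ over $k$, and $f$ a function on $U$ such that $U\to\bA^1_{S'}$ is universally locally acyclic relatively to a complex $\sF$. Then the extension by zero of $\sF\ot\sL(tf)$ to $U\times\bP^1_t$ is universally locally acyclic over $S'\times\bP^1_t$.
\end{lemma}

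\begin{proof}
The extension by zero of $\sL(ty)$ to $\bA^1_y\times\bP^1_t$ is universally locally acyclic over $\bP^1_t$ (\cite{La} 1.3.1.2). We conclude by the transitivity of local acyclicity (\cite{SGA45} Th.\ finitude, Appendice 2.7).
\end{proof}

\subsection{}\label{defdelta}
Let $X$ be smooth and $C$ a support cone of $\sF$. By \ref{ula}, $\Phi(\sF,f)$ is supported on $Z(f)$. If $Z$ is open and closed in $Z(f)$, the restriction $\Phi(\sF,f)|_Z$ is therefore a $\s$-hermitian complex on $Z$. If moreover $Z$ is proper, we put
\[
\d(\sF,f,Z)=\d(Z,\Phi(\sF,f)|_Z).
\]
For a point $u\notin Z(f)$, we put $\d(\sF,f,u)=0$.

If $\sF$ comes from a symmetric complex, this class does not depend on the system $(\zeta_m)$. Indeed, the closed subgroup generated by $\tau_\infty$ then acts continuously on the determinants of the even and odd cohomology. A basis of such a line fixed by one topological generator is fixed by all of them.

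\subsection{}\label{invariant}
Let $F$ be an extension of $k$ with algebraic closure $\ol F$, and $X$ an $F$-scheme. We call a $\s$-hermitian complex $\sF$ on $X_{\ol F}$ \emph{invariant} if $\rho^*\sF\cong\sF$ for every $\rho\in\Aut(\ol F/F)$.

If $\sF$ is invariant and $f$ is defined over $F$, then $\Phi(\sF,f)$ is invariant. Indeed, $\rho$ fixes the roots of unity, so it commutes with $\tau$. A lift of $\rho$ to $\ol\eta_\infty$ fixing the $t^{1/m}$ thus conjugates $\tau_\infty$ into another lift of $\tau$ as in \ref{tau}.

\section{The discriminant cycle}

\subsection{}\label{deform}
In this section, $X$ is smooth of pure dimension $n$, $\sF$ is a $\s$-hermitian complex on $X$, and $C=\bigcup_aC_a$ is a support cone of $\sF$ with irreducible components $C_a$. Let $f$ and $g$ be functions on $X$, and $Z$ an open and closed subset of $Z(f)$, proper over $k$.

Let $\mathcal Z\subset X\times S$ be the closed set of pairs $(x,s)$ with $df(x)+s\,dg(x)\in C$. We have $\mathcal Z=Z_S\sqcup\mathcal Z'$, where $Z_S$ is open and closed, proper over $S$, and has closed fiber $Z$. To see this, compactify $\mathcal Z$ over $S$. The set $Z$ is open and closed in the closed fiber, so it lifts to an open and closed subset, as $S$ is henselian. This lift misses the boundary, because its closed fiber does.

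Let $k'$ be an algebraic closure of the function field of $S$, and $Z'$ the fiber of $Z_S$ over $k'$. By conservation of number (\cite{Fu} 10.2, 20.3), we have
\begin{equation}\label{conserv}
(C_a,df)_Z=(C_a,d(f+sg))_{Z'} .
\end{equation}

\begin{proposition}\label{continuity}
We have $\d(\sF,f,Z)=\d(\sF_{k'},f+sg,Z')$.
\end{proposition}

\begin{proof}
We realize both sides on stalks of one lisse sheaf on $B$. Choose a compactification $\ol X$ of $X$. Put $U=(X\times S)-\mathcal Z'$, and let $Y$ be the complement of $U$ in $\ol X\times S$. The closed subsets $Y$ and $Z_S$ are disjoint. Let $\sM$ be the extension by zero of $\sF\ot\sL(t(f+sg))$ from $X\times B$ to $\ol X\times\ol B$, and let $\mathrm{pr}$ be the projection to $\ol B$.

The complex $\sM$ is universally locally acyclic over $\ol B$ on $X\times B$, since $\sL$ is lisse. It is also so on $(U-Z_S)\times_S\ol B$. This follows from \ref{ula}, because $(f+sg,s)$ is transversal on $U-Z_S$ to the pull-back of $C$.

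For $W$ \'etale over $B$, let $j_W:\ol X\times W\to\ol X\times\ol B$ be the canonical map, and let $\Psi_W$ be the restriction of $\R j_{W*}j_W^*\sM$ to $\ol X\times S$. Since $\sM$ vanishes on $\ol X\times S$, local acyclicity shows that $\Psi_W$ vanishes on $U-Z_S$. By proper base change,
\[
\R\G(\ol X\times W,\sM)=\R\G(\ol X\times S,\Psi_W)=\R\G(Z_S,\Psi_W)\oplus\R\G(Y,\Psi_W).
\]
This is functorial in $W$. So the first summand defines a direct factor $\sG^i$ of the constructible sheaf $\R^i\mathrm{pr}_*\sM|_B$.

Let $B'\to\ol B$ be a morphism from a strictly local scheme whose closed point $s'$ maps to $S$. The same construction over $B'$, with $\ol X\times s'$ in place of $\ol X\times S$, decomposes the pull-back of $\R^i\mathrm{pr}_*\sM$. The restriction maps respect the supports, so the proper base change isomorphism respects the two decompositions. Hence the formation of $\sG$ commutes with such a base change.

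We deduce that $\sG$ is lisse. As $B$ is normal, it suffices to show that, for every point $b$ of $B$, a specialization map from the stalk at $b$ to the generic stalk is bijective. Choose a valuation ring with algebraically closed fraction field whose spectrum $B'$ dominates $\ol B$, and has a point $b'$ above $b$. Let $\eta'$ be the generic point of $B'$. All the localizations of $B'$ are strictly local. By local acyclicity, the restriction of $\sM$ to $X\times B'_{b'}$ is thus the derived direct image of its restriction to $X\times\eta'$. Therefore the complexes $\Psi_W$, for $W=B'_{b'}$ and $W=\eta'$, agree on $X\times s'$. Taking cohomology on $Z$ gives the assertion.

The cup product and the trace map define a hermitian pairing on $\sG$, and $\g$ induces a compatible $\s$-semilinear isomorphism $\zeta^*\sG\to\sG$. Now take for $B'$ the henselization of $\bP^1_k$ at $\infty$, embedded by $s=0$, and then the henselization of $\bP^1_{k'}$ at $\infty$, lying over the generic point of $S$. Both map to $\ol B$, compatibly with $t\mapsto\zeta t$. The geometric generic stalks of $\sG$ on these two traits are
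\[
\h^*(Z,\Phi(\sF,f))\quad\text{and}\quad\h^*(Z',\Phi(\sF_{k'},f+sg)),
\]
with their pairings and their semilinear maps. In particular, the pairing on $\sG$ is perfect. We conclude by \ref{path}.
\end{proof}

\begin{lemma}\label{morse}
Assume that $X$ is affine. Let $V$ be a finite dimensional space of functions which surjects onto $\mathscr O_{X,x}/\mathfrak m_x^3$ for every closed point $x$. Then
\[
I_a=\{(g,x)\in V\times X\,;\,dg(x)\in C_a\}
\]
is integral, and $I_a\to V$ is generically \'etale.
\end{lemma}

\begin{proof}
The scheme $I_a$ is a bundle of affine spaces over $C_a$, so it is integral of dimension $\dim V$. It is \'etale over $V$ at $(g,x)$ if the graph of $dg$ meets $C_a$ transversally at a smooth point $dg(x)$. Fix a smooth point $\omega$ of $C_a$. Since $p\ne2$, every symmetric matrix is a Hessian. So the tangent spaces at $\omega$ to the graphs through $\omega$ are all the Lagrangian subspaces transversal to the fiber of $\T^*X$.

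The Lagrangian Grassmannian is irreducible. It is thus enough to check that an $n$-dimensional subspace $W$ of a symplectic space of dimension $2n>0$ has a Lagrangian complement. Choose $v\notin W\cup W^\perp$. Then $W\cap v^\perp$ has dimension $n-1$ and injects into $v^\perp/kv$. By induction it has a Lagrangian complement there, whose inverse image in $v^\perp$ is a complement of $W$.
\end{proof}

\begin{proposition}\label{milnor}
There is a unique cycle $DC(\sF)=\sum_ad_a[C_a]$, with $d_a\in G$, such that
\begin{equation}\label{milnoreq}
\d(\sF|_U,f,u)=(DC(\sF),df)_u
\end{equation}
for every \'etale $U\to X$, every $f:U\to\bA^1$ and every isolated point $u$ of $Z(f)$. It does not depend on $C$, and it commutes with \'etale pull-back and with extension of $k$. In the situation of {\rm\ref{invariant}}, the cycle of an invariant complex is fixed by $\Aut(\ol F/F)$.
\end{proposition}

\begin{proof}
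Assume first that $X$ is affine, and choose $V$ as in \ref{morse}. Let $g$ be the generic element of $V$, viewed over an algebraic closure of $k(V)$. By \ref{morse}, $Z(g)$ is the disjoint union of the finite non-empty sets $Z_a=dg^{-1}(C_a)$, the intersections are transversal, and each $Z_a$ is a single Galois orbit. By \ref{invariant}, the class $d_a=\d(\sF,g,x)$ does not depend on $x\in Z_a$.

Let $f\in V$ and let $u$ be an isolated point of $Z(f)$. Apply \ref{continuity} to $f$, $g$ and $Z=\{u\}$. The function $f+sg$ is again a generic element of $V$ over $k$. So each point of $Z'$ lying over $C_a$ contributes $d_a$, and by \eqref{conserv} there are $(C_a,df)_u$ such points. This proves \eqref{milnoreq} for $f\in V$.

For a general $k$-point $(f,u)$ of $I_a$, the formula reads $d_a=\d(\sF,f,u)$. This gives the uniqueness, and shows that the cycle is unchanged when $V$, $C$ or $k$ is enlarged. Hence \eqref{milnoreq} holds for all functions on $X$.

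Let $U\to X$ be \'etale with $U$ affine, and let $C'$ be a component of the inverse image of $C_a$. For general $(f,u)\in I_a$, the covector $df(u)$ is a smooth point of $C$ and lifts to a point of $C'$, lying over some $u'\in U$. The coefficient of $C'$ in $DC(\sF|_U)$ is then $\d(\sF|_U,f,u')=d_a$. So the construction commutes with \'etale pull-back. It therefore glues on an arbitrary $X$, and \eqref{milnoreq} holds in general. The last assertion follows from \ref{invariant} by transport of structure.
\end{proof}

\section{The projective line}

\begin{proposition}\label{line}
Let $\sQ$ be a $\s$-hermitian complex on $\bP^1_y$ whose cohomology sheaves are lisse near $\infty$. Then
\[
\d(\bP^1,\sQ)=\sum_{u\in\bA^1}\d(\Phi(\sQ,y)_u)+\nu(\sQ_\infty).
\]
\end{proposition}

\begin{proof}
Let $j:\bA^1\to\bP^1$ and $i:\{\infty\}\to\bP^1$ be the inclusions. Let $\sL_!$ be the extension by zero of $\sL(ty)$ to $\bP^1\times\Gm$. In the coordinate $ty$ it is a constant family over $\Gm$. Since $\sQ$ is lisse near $\infty$ and $\sL_!$ is lisse elsewhere, $\sQ\ot\sL_!$ is locally acyclic over $\Gm$. On each fiber its pairing is perfect, because $j_!\sL=\R j_*\sL$. By \ref{path}, applied to its direct image on $\Gm$, we get
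\begin{equation}\label{0infty}
\d(\bP^1,\Psi_0(\sQ\ot\sL_!))=\d(\bP^1,\Psi_\infty(\sQ\ot\sL_!)).
\end{equation}
Recall that $\R\G_c(\bA^1,\sL)=0$. The complex $\Psi_\infty(\sL_!)$ vanishes on $\bA^1$ by \ref{ula} and has no global cohomology, so it is zero. Hence $\Psi_\infty(\sQ\ot\sL_!)$ vanishes at $\infty$, and the right hand side of \eqref{0infty} is $\sum_u\d(\Phi(\sQ,y)_u)$.

Put $\Xi=\Psi_0(\sL_!)$. We have $\Xi|_{\bA^1}=A$ and $\Psi_0(\sQ\ot\sL_!)=\sQ\ot\Xi$. Since $\R\G(\bP^1,\Xi)=0$, the boundary map $A[-1]=\R\G(\bA^1,A)[-1]\to i^!\Xi$ is an isomorphism. In other words, the composition $i_*A[-1]\to j_!A\to\Xi$ identifies $A[-1]$ with $i^!\Xi$. Consider the $\s$-modules
\[
M=\h^*(\sQ_\infty[-1]),\quad E=\h^*_c(\bA^1,\sQ),\quad P=\h^*(\bP^1,\sQ),\quad P'=\h^*(\bP^1,\sQ\ot\Xi).
\]
Let $e:M\to E$ be the boundary map, and let $\alpha:E\to P$ and $\alpha':E\to P'$ be the canonical maps. By what precedes, $M$ is the cohomology of $\sQ\ot\Xi$ with support at $\infty$, and $\alpha'e$ is the map forgetting the support. It remains to prove that $\d(P)=\d(P')+\nu(M)$.

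Both $\alpha$ and $\alpha'$ are compatible with the possibly degenerate pairing on $E$. Let $R$ be its radical. By Poincar\'e duality on $\bA^1$, the modules $W=\alpha(E)^\perp$ and $W'=\alpha'(E)^\perp$ are the images of the cohomology with support at $\infty$. Thus $W'=\alpha'e(M)\subset\alpha'(E)$. We also have $W\subset\alpha(E)$, since $i^!\sQ\to i^*\sQ$ is zero for $\sQ$ lisse near $\infty$. It follows that $W=\alpha(R)$ and $W'=\alpha'(R)$, and \ref{linalg}(i) gives
\begin{equation}\label{twoeq}
\d(P)=\d(E/R)+\nu(W),\qquad\d(P')=\d(E/R)+\nu(W').
\end{equation}

Put $N=\ker e$ and $N'=\ker(\alpha'e)$, so that $N\subset N'$. For a $\s$-module $L$, put $L^\dagger=(L[1])^*$. The long exact sequence of $j_!j^*\sQ\to\sQ$ gives $\ker\alpha\cong M/N$ and $\operatorname{coker}\alpha\cong N[1]$. Hence $W\cong N^\dagger$. On the other side, $W'\cong M/N'$. By duality, the stalk of $\sQ\ot\Xi$ at $\infty$ has cohomology $M^*$, and $P'\to M^*$ is the transpose of $\alpha'e$. So the long exact sequence of $j_!j^*\sQ\to\sQ\ot\Xi$ gives $\ker\alpha'\cong N'^\dagger$.

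We can now compute the class of $R$ in the Grothendieck group of $\s$-modules in two ways:
\[
[M]-[N]+[N^\dagger]=[R]=[M]-[N']+[N'^\dagger].
\]
Hence $L=N'/N$ satisfies $[L]=[L^\dagger]$. The operation $\dagger$ exchanges even and odd degrees and preserves $\nu$. So $\nu(L^{\rm ev})=\nu(L^{\rm odd})$, and $\nu(L)=0$. Finally, \eqref{twoeq} gives
\[
\d(P)+\d(P')=\nu(N)+\nu(M)+\nu(N')=\nu(M)+\nu(L)=\nu(M).\qedhere
\]
\end{proof}

\section{The index formula}

\subsection{}\label{quadric}
Let $b$ be the generic quadratic form on $\bP^N$. Let $F$ be a purely transcendental extension of the field generated over $k$ by the coefficients of $b$, and $H\subset\bP^N_F$ the quadric $b=0$. By the Gram-Schmidt process, $b$ is equivalent to a diagonal form whose coefficients belong to a set of independent generators of $F$. Hence $b$ is anisotropic. By Springer's theorem (\cite{Lam} VII 2.7), it stays anisotropic over every extension of odd degree. As $p$ is odd, \emph{every zero-cycle on $H$ defined over the perfect closure of $F$ has even degree.}

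\begin{lemma}\label{parity}
Let $X\subset\bP^N_F$ be a smooth closed subscheme of pure dimension $n$. Let $D$ be a conical $n$-cycle on $\T^*X_{\ol F}$ with coefficients in $G$, fixed by $\Aut(\ol F/F)$ and supported above $X\cap H$. Then $(D,0)=0$.
\end{lemma}

\begin{proof}
The cycle $D$ is a linear combination of sums over Galois orbits of irreducible cones. Each such sum is defined over the perfect closure of $F$. Its refined intersection with the zero section is a zero-cycle class on $X\cap H$ over that field, and so has even degree.
\end{proof}

\begin{theorem}\label{index}
Let $\sF$ be a $\s$-hermitian complex on a smooth projective $k$-scheme $X$ of pure dimension $n$. Then $\d(X,\sF)=(DC(\sF),0)$.
\end{theorem}

\begin{proof}
We argue by induction on $n$. The case $n=0$ is \eqref{milnoreq}, since $\Phi(\sF,0)=\sF$. Let $n>0$, embed $X$ in $\bP^N$, and choose a support cone $C$ containing the zero section. Let $a$ and $b$ be independent generic quadratic forms, $F$ the field generated by their coefficients, and extend the scalars to $\ol F$. Put $X_0=X\cap H$ and $X_1=X_0\cap\{a=0\}$.

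Quadratic forms generate the $1$-jets of $\mathscr O_X(2)$, and $\dim C=n$. Counting dimensions, we obtain the following properties.
\begin{itemize}
\item[(1)] At no point of $X_0$ does $db$ belong to $C$ ($n+1$ conditions, $n$ parameters).
\item[(2)] At no point of $X_1$ does a non-trivial linear combination of $da$ and $db$ belong to $C$ ($n+2$ conditions, $n+1$ parameters).
\item[(3)] The set $Z(a/b)\subset X-X_0$ is finite ($n$ conditions, $n$ parameters).
\end{itemize}
In particular, $X_0$ and $X_1$ are smooth of codimension $1$ and $2$. The induction hypothesis, \ref{milnor} and \ref{parity} show that
\begin{equation}\label{vanish}
\d(X_i,\sF')=0\quad\text{for every invariant $\s$-hermitian complex $\sF'$ on $X_i$}.
\end{equation}

Let $\wt X\subset X\times\bP^1_y$ be defined by $a=yb$, with its projections $\pi:\wt X\to X$ and $g:\wt X\to\bP^1$. The map $\pi$ is the blow-up of $X_1$, and it is $C$-transversal by (2). By \ref{cones}(b), $\pi^*\sF$ is $\s$-hermitian for the pull-back of $h$. Since $\pi$ has degree $1$, the map $\sF\to\R\pi_*\pi^*\sF$ respects the pairings. As the pairing on $\sF$ is perfect, $\R\pi_*\pi^*\sF$ is the orthogonal sum of $\sF$ and of an invariant $\s$-hermitian complex supported on $X_1$. Put $\sQ=\R g_*\pi^*\sF$. By \eqref{vanish},
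\[
\d(X,\sF)=\d(\wt X,\pi^*\sF)=\d(\bP^1,\sQ).
\]

The map $g$ is $\pi^\circ C$-transversal along $\pi^{-1}(X_0)$. Indeed, at a point above $X_1$, a non-zero covector of $\bP^1$ does not come from $X$ at all. At a point above $X_0-X_1$, we use (1). It follows that $\sQ$ is lisse near $\infty$, and that $\Phi(\pi^*\sF,g)$ is supported on $Z(a/b)$. We have $\sQ_\infty=\R\G(X_0,\sF|_{X_0})$, so $\nu(\sQ_\infty)=0$ by \eqref{hypeq} and \eqref{vanish}. Now \ref{line} and \eqref{milnoreq} give
\[
\d(X,\sF)=\sum_{u\in Z(a/b)}\d(\sF,a/b,u)=(DC(\sF),d(a/b))_{Z(a/b)}.
\]

Let $C'$ be a component of $C$. It is defined over $k$. Its pull-backs by the sections $d(a/b)$ and $0$ have the same class in $\mathrm{CH}_0((X-X_0)_F)$. By the localization sequence, the difference $0^![C']-d(a/b)^![C']$ in $\mathrm{CH}_0(X_F)$ comes from $X_0$. It has even degree by \ref{quadric}, which ends the proof.
\end{proof}

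\begin{corollary}\label{compare}
Let $F$ and $H$ be as in {\rm\ref{quadric}}, and $Z$ a closed subscheme of $\bP^N_F$. Let $\sM$ and $\sM'$ be invariant $\s$-hermitian complexes on $Z_{\ol F}$ which are \'etale locally isomorphic outside $H$. Then $\d(Z_{\ol F},\sM)=\d(Z_{\ol F},\sM')$.
\end{corollary}

\begin{proof}
Let $i:Z\to\bP^N$ be the inclusion. An \'etale $Z$-scheme is locally the restriction of an \'etale $\bP^N$-scheme. By \ref{milnor}, the cycle $DC(i_*\sM)-DC(i_*\sM')$ is therefore supported above $H$, and it is Galois invariant. We apply \ref{index} and \ref{parity}.
\end{proof}

\section{The conductor formula}

\begin{theorem}\label{general}
Let $\sF$ be a $\s$-hermitian complex on a smooth quasi-projective $k$-scheme $X$ of pure dimension $n$, and $C$ a support cone of $\sF$. Let $f:X\to\bA^1$ be a function, and $Z$ an open and closed subset of $Z(f)$ which is proper over $k$. Then
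\[
\d(\sF,f,Z)=(DC(\sF),df)_Z .
\]
\end{theorem}

We argue by induction on $\dim Z$, for all $k$, $X$, $\sF$, $C$ and $f$ at once. The case of a finite $Z$ is \ref{milnor}. The inductive step is prepared in \ref{setup} and \ref{three}, and completed in \ref{end}.

\subsection{}\label{setup}
Assume that $\dim Z>0$. After shrinking $X$, we may assume that $Z=Z(f)$. Choose an immersion $X\subset\bP^N$, so that $Z$ is closed in $\bP^N$. Let $a$ be a generic linear form and $b$ an independent generic quadratic form. Let $F$ be the field generated by their coefficients and $H$ the quadric $b=0$. We extend the scalars to $\ol F$.

Let $\varphi:X'\to X$ be the total space of $\mathscr O(-1)\oplus\mathscr O$, with fiber coordinates $z$ and $w$. Then $za$ and $z^2b$ are functions on $X'$. We identify $X$ with the zero section and put
\[
\sF'=\varphi^*\sF(1)[2],\qquad f'=f+z^2b+w^2 .
\]
The complex $\sF'$ is $\s$-hermitian, with support cone $\varphi^\circ C$. In a local trivialization of $\mathscr O(1)$, the set $Z(f'+sza)$ is given by
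\begin{equation}\label{crit}
w=0,\qquad 2zb+sa=0,\qquad df+z^2db+sz\,da\in C .
\end{equation}

Take first $s=0$. The solutions with $z=0$ form $Z$. For $z\neq0$, a point of $C$ and the value of $z$ determine the $1$-jet of $b$. These are $n+1$ conditions depending on $n+1$ parameters, so such solutions are finite in number. Hence $Z$ is open and closed in $Z(f')$.

Take now $s$ transcendental. The solutions with $z=0$ form $Z\cap\{a=0\}$. Those with $z\neq0$ are again finite in number, by the same count for the $1$-jet of $a$. Hence $\dim Z(f'+sza)<\dim Z$. The induction hypothesis, \ref{continuity} and \eqref{conserv} now give
\begin{equation}\label{upstairs}
\d(\sF',f',Z)=(DC(\sF'),df')_Z .
\end{equation}

Let $\Theta$ be the stalk at the origin of $\Phi(A(1)[2],z^2+w^2)$ on $\bA^2$. The nearby cycles of $\sL(tz^2)$ at $t=\infty$ are supported at $z=0$, where they have rank $1$ and sit in degree $1$ (\cite{La} 2.4.3, applied to the direct image of $A$ by $z\mapsto z^2$). By the K\"unneth formula, $\Theta$ is a $\s$-hermitian module of rank $1$ in degree $0$. By \ref{herm}, it has a basis $e$ with $\g e=e$ and $h(e,e)\in\L^\times$. So $\Theta\ot\Theta$ is isomorphic to the unit object $A$.

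\begin{lemma}\label{three}
With the notation of {\rm\ref{setup}}, we have:
\begin{itemize}
\item[(i)] $\d(\sF',f',Z)=\d(\sF\ot\Theta,f,Z)$;
\item[(ii)] if $DC(\sF\ot\Theta)=\sum_id_i[C_i]$, then $DC(\sF')=\sum_id_i[\varphi^\circ C_i]$;
\item[(iii)] $(\varphi^\circ C_i,df')_Z\equiv(C_i,df)_Z\pmod 2$ for every component $C_i$ of $C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) \'Etale locally on $X-H$, we can trivialize $\mathscr O(-1)$ so that $b=1$. Then $X'=X\times\bA^2$ and $f'=f+z^2+w^2$. By \eqref{kunneth}, the $\s$-hermitian complexes $\Phi(\sF',f')|_Z$ and $\Phi(\sF\ot\Theta,f)|_Z$ are \'etale locally isomorphic outside $H$. They are invariant by \ref{invariant}, so \ref{compare} applies.

(ii) The question is local, so we may assume that $X$ is affine and $X'=X\times\bA^2$. By \ref{morse}, there are a function $g$ on $X$ and a point $u$ such that $dg(u)$ is a smooth point of $C$ lying on $C_i$, at which the intersection is transversal. The function $g+z^2+w^2$ has the same property at $(u,0,0)$ with respect to $\varphi^\circ C_i$. We conclude by \eqref{milnoreq} and \eqref{kunneth}.

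(iii) The cone $\varphi^\circ C_i$ lies in the subbundle $\varphi^*\T^*X$ of $\T^*X'$, so we may first intersect the graph of $df'$ with this subbundle. By \eqref{crit}, this intersection is defined in $X'$ by the regular sequence $(zb,w)$. Its cycle is $[X]+[Y]$, where $Y=\{b=w=0\}$. The term $[X]$ contributes $(C_i,df)_Z$. The part on $Z$ of the contribution of $[Y]$ is a zero-cycle class on $Z\cap H$ defined over $F$. It has even degree by \ref{quadric}.
\end{proof}

\subsection{}\label{end}
{\em Proof of Theorem {\rm\ref{general}}.} By \eqref{upstairs} and \ref{three}, we have
\[
\d(\sF\ot\Theta,f,Z)=(DC(\sF\ot\Theta),df)_Z .
\]
We apply this to $\sF\ot\Theta$ in place of $\sF$, and use $\Theta\ot\Theta\cong A$. \hfill$\Box$

\subsection{}
{\em Proof of Theorem {\rm\ref{main}} and Corollary {\rm\ref{maincor}}.} Put $DC(\sF)=DC(\sF\ot_\L A)$. Formula \eqref{mainformula} is \ref{general}, and the uniqueness is part of \ref{milnor}. Assertion (i) of \ref{maincor} is \ref{index}. For (ii), shrink $Y$ so that it is affine and has an \'etale coordinate $x$. Then $X$ is quasi-projective, and $Z(x\circ f)$ is closed in $X_y$, hence proper. Since $\Phi$ commutes with proper push-forward, we have $\d_y(\R f_*\sF)=\d(\sF,x\circ f,Z(x\circ f))$. We apply \eqref{mainformula}. \hfill$\Box$

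\begin{corollary}\label{twist}
Let $\sF$ be a symmetric complex on a smooth connected projective $k$-scheme $X$, and $\sV$ a lisse $\L$-sheaf of rank $r$ with a perfect symmetric pairing $\sV\ot\sV\to\L$. For any closed point $x$, we have
\[
\d(X,\sF\ot\sV)=r\,\d(X,\sF)+\chi(X,\sF)\{\det\sV_x\}.
\]
\end{corollary}

\begin{proof}
We have $\Phi(\sF\ot\sV,f)_u=\Phi(\sF,f)_u\ot\sV_u$, and all the stalks of $\sV$ are isometric. By \eqref{milnoreq}, $DC(\sF\ot\sV)$ does not change when $\sV$ is replaced by the constant sheaf $\sV_x$. By \ref{index}, neither does $\d(X,\sF\ot\sV)$. For a constant sheaf, it suffices to diagonalize the form.
\end{proof}

\begin{corollary}\label{bloch}
Let $X$ be smooth of pure dimension $2m$, and equip $\L(m)[2m]$ with its canonical pairing. Then $DC(\L(m)[2m])=m\{-1\}\,[\T^*_XX]$. If $f:X\to Y$ is a flat projective morphism to a smooth curve, smooth outside the fiber of $y$, then
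\[
\d_y(\R f_*\L(m)[2m])=m\,a_y(\R f_*\L)\,\{-1\}.
\]
\end{corollary}

\begin{proof}
The cycle is $d\,[\T^*_XX]$. Since it commutes with \'etale pull-back, $d$ depends only on $m$. For $X=\bP^{2m}$, the self-intersection of the zero section is odd, and \eqref{defdisc} equals $m\{-1\}$. So $d=m\{-1\}$ by \ref{index}. The second assertion follows from \ref{maincor}(ii) and Bloch's conductor formula $(\T^*_XX,df)_{X_y}=-a_y(\R f_*\L)$ (\cite{Sa2} 2.2.4).
\end{proof}

\subsection{}\label{proofjac}
{\em Proof of Theorem {\rm\ref{jac}}.} (i) Let $f:X\to Y$ be a regular projective model of the curve. We may assume that $f$ is smooth over $Y^\circ=Y-\{y\}$. Let $e$ be the number of irreducible components of $X_y$, and put $\sQ=\R f_*\bQ_\ell(1)[2]$. By the decomposition theorem (\cite{BBD} 6.2.5), $\sQ$ is the sum of its shifted perverse cohomology sheaves. Those of degree $\pm1$ are lisse, and
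\[
{}^p\mathscr H^0(\sQ)=j_*\sV[1]\oplus E,
\]
where $\sV=\R^1f_*\bQ_\ell(1)|_{Y^\circ}=V_\ell J$ and $E$ is a vector space placed at $y$.

The pairing of $\sQ$ induces a perfect pairing on ${}^p\mathscr H^0(\sQ)$. The two summands have no common simple constituent, so they are orthogonal. On $\sV$, the pairing is the cup product of the fibers up to a universal sign, and this fixes our sign for the Weil pairing. The functor $\Phi(-,x)_y$, for a local coordinate $x$, kills lisse complexes. It therefore transforms the two maps from ${}^p\tau_{\leqslant0}\sQ$ to $\sQ$ and to ${}^p\mathscr H^0(\sQ)$ into isomorphisms respecting the pairings. Hence
\[
\d_y(\sQ)=\d_y(j_*\sV[1])+\{\det E\}.
\]

The group $\h^0_y({}^p\tau_{\leqslant0}\sQ)=\h^0_y(\sQ)=\h^2_{X_y}(X,\bQ_\ell(1))$ is the space $\bQ_\ell^e$ spanned by the components of $X_y$, with the intersection form. It surjects onto $E$ compatibly with the pairings, so $E$ is its quotient by the radical. The quotient of $\mathbb Z^e$ by the radical is a negative definite lattice of rank $e-1$. By Raynaud's theorem (\cite{BLR} 9.6, Theorem 1), its discriminant group is the component group of $J$ at $y$. Thus $\{\det E\}=\{(-1)^{e-1}c_y(J)\}$.

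The same decomposition of $\sQ$ gives $-a_y(\R f_*\bQ_\ell)=a_y(J)+e-1$. By \ref{bloch}, we have $\d_y(\sQ)=(a_y(J)+e-1)\{-1\}$, and (i) follows.

(ii) The relative Frobenius morphism of the curve identifies $V_\ell J^{(p)}$ with $V_\ell J$ and multiplies the cup product by $p$. In particular, the two conductors agree. The module $\Phi(j_*\sV[1],x)_y$ sits in degree $0$ and has rank $a_y(J)$ (\cite{La} 2.4.3). So multiplying the pairing by $p$ adds $a_y(J)\{p\}$ to $\d_y(j_*\sV[1])$. By (i), the integer $p^{a_y(J)}c_y(J)c_y(J^{(p)})$ is a square in $\bQ_\ell$ for every $\ell\neq p$. Hence it is a perfect square. \hfill$\Box$

\begin{remark}
Let $p=3$ and let $J$ be the elliptic curve $v^2=u^3+xu+x$ over $k(x)$. At $x=0$, it has reduction type $\mathrm{II}$, a trivial component group and conductor exponent $3$, of which the Swan conductor accounts for $1$. By \ref{jac}(ii), the component group of $J^{(3)}$ must have order $3$ times a square. Indeed, after $u\mapsto u-x$, the curve $J^{(3)}$ becomes $v^2=u^3+x^3u-x^4$, which has type $\mathrm{IV}^*$ and a component group of order $3$. The two curves have isomorphic Tate modules at every $\ell\neq3$, and only the pairing tells them apart.
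\end{remark}

\end{document}
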